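# Pencils on Fano Threefolds and the Kodaira Dimension of Moduli Spaces of K3 Surfaces

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

Let $\Lambda=3U\oplus 2E_8(-1)$ be the K3 lattice. For a primitive sublattice $T\subset\Lambda$ of signature $(2,r)$ let $\mathcal D_T$ be a component of
$$\{[z]\in\mathbb P(T\otimes\mathbb C);\ z^2=0,\ z\cdot\bar z>0\}.$$
Let $\Gamma_T$ be the group of isometries of $T$ which preserve $\mathcal D_T$ and act trivially on $T^\vee/T$. Its elements extend to $\Lambda$ by the identity on $T^\perp$. We put $\mathcal F_T=\Gamma_T\backslash\mathcal D_T$. If $h\in\Lambda$ is primitive with $h^2=2d>0$, then
$$L=h^\perp\cong 2U\oplus2E_8(-1)\oplus\langle-2d\rangle,$$
and $\mathcal F_{2d}:=\mathcal F_L$ is the 19-dimensional moduli space of complex polarized K3 surfaces of degree $2d$.

We prove two results on the Kodaira dimension of these spaces.

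**Theorem 1.1.** *$\mathcal F_{2d}$ is not of general type if*
$$d\in\{42,43,44,45,47,48,49,51,55,59\}.$$

Gritsenko, Hulek and Sankaran [GHS1] showed that $\mathcal F_{2d}$ is of general type for $d\ge62$ and for $d=46,50,54,57,58,60$. Peterson and Sankaran [PS] added $d=52$. This leaves thirteen values $d\ge42$, and the theorem decides ten of them. So the known list is complete in the range $d\ge 42$, with the possible exception of $d=53,56,61$.

Earlier upper bounds concern much smaller degrees. Unirationality is known for $d\le13$ and $d=15,17,19,20,21$, by work of Mukai (see the references in [P]), Farkas and Verra [FV1, FV2] and Meng [Me]. Peterson [P] proved $\kappa=-\infty$ for $d\le15$. His computations also predict Theorem 1.1 for the listed values other than 51 and 59, under the assumption that Noether–Lefschetz divisors generate the effective cone. We make no such assumption.

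**Theorem 1.2.** *For $d=48$ and $d=55$ one has $1\le\kappa(\mathcal F_{2d})\le18$.*

To our knowledge these are the first spaces $\mathcal F_{2d}$ whose Kodaira dimension is known to be positive but not maximal. For $d=42,43,49,51,59$ the lower bound of Kondō [Ko] and [GHS1] now gives $0\le\kappa\le18$.

The proof of Theorem 1.1 compares the weight of a modular form with its number of zeros on a rational curve. Our curves are anticanonical pencils on a Fano threefold of genus 12 whose base locus splits into three rational curves. They only sweep out a subvariety of codimension 2 in $\mathcal F_{2d}$, and the form may vanish there. Passing to a leading Taylor coefficient raises the weight. We choose the pencils so that they meet other branches of the relevant Noether–Lefschetz loci, and the resulting zeros pay for this increase.

Pencils with a reducible base curve appear in [CHNP], and intersections of K3 pencils with Noether–Lefschetz divisors are studied in [MP]. Bounding effective classes by a curve which covers a divisor and meets it non-negatively is a familiar device for moduli of curves. We apply it twice in succession.

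## 2 The upper bound

This section is devoted to

**Theorem 2.1.** *If $d\in\{42,43,44,45,47,48,49,51,55,59\}$, then $\kappa(\mathcal F_{2d})<19$.*

We use the following known results. A $V_{22}$ is a smooth Fano threefold $X$ with $\operatorname{Pic}X=\mathbb ZK_X$ and $-K_X^3=22$. A root is a vector of square $-2$.

**(A)** Let $S$ be a K3 surface with an ample class $H$ of degree 22. Then $(S,H)$ is Brill–Noether general unless there is $\xi\in\operatorname{Pic}S$ for which $(H\xi,\xi^2)$ is one of
$$(1,0),\dots,(6,0),\quad(7,2),(8,2),(9,2),\quad(10,4),(11,4),$$
see [GLT]. By Mukai's theorem a Brill–Noether general $(S,H)$ is an anticanonical divisor in a $V_{22}$ ([Mu], see also [GLT]). The embedding is unique up to isomorphism if $\operatorname{Pic}S=\mathbb ZH$ [BKM].

**(B)** The map from deformations of such a pair $(X,S)$ to deformations of $(S,H)$ is étale ([Be], using $b_3(X)=0$).

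**(C)** For $r\ge9$ the variety $\mathcal F_T$ has a projective toroidal compactification with canonical quotient singularities. The branch divisors in the interior come from reflections $\sigma$ with $\pm\sigma\in\Gamma_T$ ([GHS1, Theorem 2.1], with the appendix of [Ma]).

**(D)** If $T$ contains $2U$, then two primitive vectors of $T^\vee$ with the same square and the same class in $T^\vee/T$ are $\Gamma_T$-equivalent (Eichler's criterion, [GHS2]).

We now introduce the Picard lattices of our pencils. For a triple $e=(e_1,e_2,e_3)$ with sum 22, let $M$ have a basis $C_1,C_2,C_3$ with
$$C_i^2=-2,\qquad C_iC_j=12-e_k\qquad(\{i,j,k\}=\{1,2,3\}).$$
Then $H=C_1+C_2+C_3$ satisfies $H^2=22$ and $HC_i=e_i$.

We identify $M^\vee$ with $\mathbb Z^3$ by $n\mapsto(nC_1,nC_2,nC_3)$. The sublattice $M$ is then spanned by the rows of the Gram matrix, and congruences between vectors are taken modulo $M$ unless stated otherwise. Put
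$$\Delta=\det M,\qquad Q(n)=-\Delta\, n^2,\qquad \deg n=nH=n_1+n_2+n_3.$$
Only the following six lattices will occur. They have signature $(1,2)$.

| $e$ | $\Delta$ | $Q(x,y,z)$ | $(p_1,p_2,p_3)$ |
|---|---|---|---|
| $(6,8,8)$ | 320 | $32x^2+12y^2+12z^2-64xy-64xz-56yz$ | $(68,40,40)$ |
| $(8,7,7)$ | 324 | $12x^2+21y^2+21z^2-60xy-60xz-66yz$ | $(39,54,54)$ |
| $(6,9,7)$ | 312 | $32x^2+5y^2+21z^2-56xy-72xz-54yz$ | $(69,24,56)$ |
| $(10,7,5)$ | 288 | $21y^2+45z^2-48xy-48xz-78yz$ | $(9,60,84)$ |
| $(10,6,6)$ | 288 | $32y^2+32z^2-48xy-48xz-80yz$ | $(8,72,72)$ |
| $(10,8,4)$ | 288 | $12y^2+60z^2-48xy-48xz-72yz$ | $(12,48,96)$ |

The last column is defined by $p_i+p_j=e_k^2+44$. Projecting to $H^\perp$ gives
$$Q(n)=\sum_i p_i\Big(n_i-\frac{e_i\deg n}{22}\Big)^2-\frac{\Delta(\deg n)^2}{22}.\tag{1}$$

By [N] we can embed $M$ primitively in $\Lambda$. From now on $T=M^\perp$. This lattice has signature $(2,17)$ and contains $2U$.

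For $n\in M^\vee$ put
$$N=N(n)=4+n^2=4-Q(n)/\Delta .$$
Since $T$ splits off $U$, there is a primitive $w\in T^\vee$ with $n+w\in\Lambda$ and $w^2=-N$. We call $w$ a *partner* of $n$. Note that $(n+w)^2=-4$.

We call $n$ *good* if $N\ge4/3$, if $2n\notin M$, and if no vector $m\equiv\pm n$ has one of the following properties:

- **(a)** $(\deg m,\,-Q(m)/\Delta)$ equals $(6,N)$, $(9,N+2)$ or $(11,N+4)$;
- **(b)** $Q(m)=\Delta(2-N)$, and for some $i$ both $m_i<0$ and $0\le\deg m<e_i$.

**Lemma 2.2.** *Let $w$ be a partner of a good vector $n$. A very general point of $w^\perp\subset\mathcal D_T$ is the period of a K3 surface $S$ on which $H$ is ample and Brill–Noether general, and on which the $C_i$ are classes of smooth rational curves.*

*Proof.* We have $\operatorname{Pic}S=M+\mathbb Z(n+w)$. Write its elements as $\xi=m+tw$ with $m\equiv tn$, and put $\delta(\xi)=(H\xi)^2-22\xi^2$. Then $\delta(\xi)\ge22t^2N$.

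First let $t=0$. If $\xi$ is primitive modulo $H$, then $\delta(\xi)=Q(a)$, where $a\in M^\vee$ is primitive and orthogonal to $H$ and $\xi$. By (1) we get $\delta(\xi)=e_i^2+44$ if $\xi\in\pm C_i+\mathbb ZH$, and $\delta(\xi)\ge147$ for every other $\xi\in M\setminus\mathbb ZH$. So $M$ contains none of the classes in (A), and its only roots of degree between 0 and 10 are the $C_i$.

A class in (A) with $t\neq0$ has $29<\delta(\xi)\le37$ and $t=\pm1$. Its component $m$ would have property (a).

Next let $\xi$ be a root with $t\ne0$, with $\xi C_i=-j<0$, and of degree $s$ where $0\le s<e_i$. Projection to the plane spanned by $H$ and $C_i$ gives
$$t^2N\ \le\ 2-\frac{j^2}2+\frac{(s-je_i/2)^2}{22+e_i^2/2}\ \le\ 2-\frac{11j^2}{22+e_i^2/2}.\tag{2}$$
Hence $t=\pm1$, and $m$ would have property (b). So there is no such root.

A root orthogonal to $H$ has $\delta=44$, hence $t=\pm1$ and $m\neq0$. Some $m_i$ is then negative, which we have just excluded. We may therefore choose the marking so that $H$ is ample.

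The class $C_i$ is effective by Riemann–Roch. If it were not an irreducible curve, it would have a component $\xi$ with $\xi C_i<0$. This component would be a root of degree less than $e_i$, which is impossible. $\Box$

**Lemma 2.3.** *In each row of the following table, $h=\sum h_iC_i$ is primitive with $h^2=2d$. The vectors $2u$ and $n$ are good, and $N(2u)\ne N(n)$. The lattice $h^\perp\subset M^\vee$ has a basis $u,y$ with $n\in2y+\mathbb Zu$.*

| $d$ | $e$ | $(h_1,h_2,h_3)$ | $u$ | $n$ | $N(2u)$ | $N(n)$ |
|---|---|---|---|---|---|---|
| 42 | $(6,8,8)$ | $(5,1,2)$ | $(0,2,-1)$ | $(2,-4,-3)$ | $37/20$ | $157/80$ |
| 43 | $(6,8,8)$ | $(2,1,4)$ | $(1,-2,0)$ | $(2,4,-2)$ | $7/5$ | $9/4$ |
| 44 | $(10,7,5)$ | $(2,3,1)$ | $(-2,1,1)$ | $(2,-2,2)$ | $3/2$ | $2$ |
| 45 | $(8,7,7)$ | $(1,2,5)$ | $(2,-1,0)$ | $(4,3,-2)$ | $5/3$ | $25/12$ |
| 47 | $(8,7,7)$ | $(1,2,6)$ | $(2,-1,0)$ | $(4,4,-2)$ | $5/3$ | $53/27$ |
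| 48 | $(6,8,8)$ | $(2,1,5)$ | $(1,-2,0)$ | $(3,4,-2)$ | $7/5$ | $43/20$ |
| 49 | $(6,9,7)$ | $(5,9,-1)$ | $(2,-1,1)$ | $(4,-1,11)$ | $68/39$ | $45/26$ |
| 51 | $(6,8,8)$ | $(2,1,6)$ | $(1,-2,0)$ | $(3,6,-2)$ | $7/5$ | $19/10$ |
| 55 | $(10,6,6)$ | $(2,6,1)$ | $(-3,1,0)$ | $(1,-1,4)$ | $14/9$ | $3/2$ |
| 59 | $(10,8,4)$ | $(3,1,5)$ | $(-2,1,1)$ | $(0,-5,1)$ | $4/3$ | $3/2$ |

*Proof.* The squares are obtained by substitution. In each row $u$ is primitive and the cross product $u\times n$ equals $\pm2(h_1,h_2,h_3)$, which gives the last assertion. It remains to check that $a\in\{2u,n\}$ is good. Write $N=N(a)$.

If $e_1=10$, the Gram matrix shows that
$$m\in M\ \Rightarrow\ 12\mid m_2+m_3,\qquad\qquad (t,0,0)\in M\iff12\mid t.\tag{3}$$
If $2a\in M$, then $2N$ is an integer. This leaves four vectors, all with $e_1=10$, and (3) excludes them. For $d=44$ use $2n\equiv(-10,0,0)$.

Suppose that $m\equiv\pm a$ has property (b). It then gives a root $m\pm w$, and (2) has the following consequences.

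- If $j\ge2$, then $N\le25/18$.
- If $j=1$ and $s>0$, then $N\le31/18$. This improves to $212/125$ for $e_i\le9$ and to $5/3$ for $e_i\le8$.
- If $s=0$ and $N>25/18$, we apply the first statement to $\pm m$. Then $m$ is a permutation of $(1,-1,0)$, and $\Delta(2-N)=e_k^2+44$, where $m_k=0$.

Consider first the vectors with $N>17/10$. Since $22N>37$, formula (1) rules out (a). By the three statements above, (b) is possible only for $d=49$, $a=(4,-2,2)$ and $m=\pm(0,1,-1)$. But the vectors $a\pm(0,1,-1)$ pair with $(0,1,0)\in M^\vee$ to $144/312$ and $208/312$, so they are not in $M$.

Seven vectors remain. The next table contains all solutions of (a) and (b) for the corresponding value of $N$. When all $e_i$ are even, $M\subset(2\mathbb Z)^3$, and we list only solutions congruent to $a$ modulo 2.

| $e$ | $a$ | (a) | (b) |
|---|---|---|---|
| $(6,8,8)$ | $(2,-4,0)$ | none | none |
| $(8,7,7)$ | $(4,-2,0)$ | $(3,3,3)$ | $(-1,1,1),\ (-1,4,4),\ (0,\pm1,\mp1)$ |
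| $(10,7,5)$ | $(-4,2,2)$ | $(2,2,2),\ (5,2,2)$ | $(-1,2,2),\ (-1,5,3),\ (*,\pm1,\mp1)$ |
| $(10,6,6)$ | $(-6,2,0)$ | $(2,2,2)$ | none |
| $(10,6,6)$ | $(1,-1,4)$ | $(3,1,2)$ | $(-1,1,2),\ (-1,5,4)$ |
| $(10,8,4)$ | $(-4,2,2)$ | $(2,2,2)$ | none |
| $(10,8,4)$ | $(0,-5,1)$ | $(2,3,1)$ | $(*,\pm1,\mp1)$ |

Column (a) is read off from (1), which leaves at most two values for each of $m_2$ and $m_3$.

For column (b), in rows 1, 4 and 6 we have $j\ge2$. By (2) this is possible only in row 6, with $s=0$. There (1) gives $Q(m)\ge240$, whereas (b) requires $Q(m)=192$. In row 2, inequality (2) leaves $s=0$, or $m_1=-1$ and $s\in\{1,7\}$. In rows 3, 5 and 7 we have $j=1$, and after substituting $m_i=-1$ the equation $Q(m)=144$ splits into linear factors. For example, in row 3 with $x=-1$ it becomes $(7y-5z-12)(y-3z+4)=0$.

None of the listed solutions is congruent to $\pm a$. In row 2, all elements of $M$ satisfy $x+y\equiv x+z\equiv0 \pmod 3$. This leaves only the test $a+(0,1,-1)=(4,-1,-1)\notin M$. In the last five rows apply (3), using the congruences

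- $(-1,5,3)\equiv-(-1,2,2)$ in row 3;
- $(-1,5,4)\equiv-(-1,1,2)$ and $a\equiv(7,1,2)$ in row 5;
- $-a\equiv(8,3,1)$ in row 7. $\Box$

Choose a compactification $\overline{\mathcal F}_T$ as in (C). Let $\lambda$ be the $\mathbb Q$-line bundle of modular forms of weight 1, let $D$ be the reduced boundary, and let $B$ be the closure of the image of the hyperplanes orthogonal to roots of $T$.

**Lemma 2.4.** *The canonical class of $\overline{\mathcal F}_T$ is $K=17\lambda-\frac12B-D$.*

*Proof.* A reflection in $\Gamma_T$ extends to a reflection of the unimodular lattice $\Lambda$, so it is the reflection in a root. We must exclude $-\sigma\in\Gamma_T$ for a reflection $\sigma$.

Such a $\sigma$ acts as $-1$ on $T^\vee/T\cong M^\vee/M$. Hence $2(M^\vee/M)$ is cyclic, being the image of $1-\sigma$. This fails for $e=(8,7,7),(10,7,5),(10,8,4)$, where $M^\vee/M$ contains $(\mathbb Z/3)^2$. It also fails for $e=(10,6,6)$, where $M^\vee/M$ contains $(\mathbb Z/4)^2$.

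In the other two cases extend $-\sigma$ to $\Lambda$. Its invariant lattice is 2-elementary of signature $(1,3)$, so its determinant is minus an even power of 2. Inside it, $M$ is the orthogonal complement of a vector whose square is $-\Delta$ times a rational square. It follows that $-Q$ takes only square values modulo any odd prime dividing $\Delta$ exactly once. But $-12$ is not a square modulo 5, which excludes $(6,8,8)$, and $-5$ is not a square modulo 13, which excludes $(6,9,7)$.

Finally, $\Delta$ has an odd prime factor, so no unipotent isometry acts as $-1$ on $T^\vee/T$. Thus $\Gamma_T$ and $\pm\Gamma_T$ contain the same translations at every cusp. By [GHS1, Theorem 2.1] there is then no branching along $D$, and the formula follows. $\Box$

Fix a row of Lemma 2.3. Let $w_1$ and $w_2$ be partners of $2u$ and $n$, and let $W_i\subset\overline{\mathcal F}_T$ be the closure of the image of $w_i^\perp$. These prime divisors are distinct because $w_1^2\ne w_2^2$. They are not components of $B$ because $2w_i\notin T$.

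**Proposition 2.5.** *There is a covering family of rational curves on $\overline{\mathcal F}_T$ whose general member $R$ satisfies*
$$0<\lambda\cdot R\le1,\qquad W_1\cdot R\ge1,\qquad W_2\cdot R\ge1,\qquad \big(\tfrac12B+D\big)\cdot R\ge19\,\lambda\cdot R .$$

*Proof.* Consider pairs $(X,S)$, where $X$ is a $V_{22}$ and $S$ is a smooth anticanonical divisor. We require a primitive embedding $M\subset\operatorname{Pic}S$ such that $H=-K_X|_S$ and the $C_i$ are smooth rational curves. By (B), every component of the family of such pairs dominates $\mathcal F_T$.

Since $H^1(\mathcal O_X)=0$, the curve $Z=C_1+C_2+C_3$ is the base locus of an anticanonical pencil $(S_t)$ with $S_0=S$. Every member contains the $C_i$, so the pencil has a period map $\mathbb P^1\to\overline{\mathcal F}_T$.

Let $f:Y\to\mathbb P^1$ be the total space of the pencil. Adjunction gives $\omega_{Y/\mathbb P^1}=f^*\mathcal O(1)$. The fibres are reduced, so the $L^2$-norm of a local generator of $\mathcal O(1)$ is locally bounded below. The Hodge metric on $\lambda$ has only logarithmic growth. Hence $\lambda$ has degree at most 1 on the pencil.

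Now let $S$ correspond to a very general point of $w_i^\perp$. By Lemma 2.2 and (A) it belongs to a pair $(X,S)$ as above. We claim that the periods of the nearby $S_t$ do not all lie on $w_i^\perp$.

Otherwise the very general member of the pencil has Picard lattice $\operatorname{Pic}S$, of rank 4. The monodromy preserves this lattice and fixes $M$ pointwise. So it sends $w_i$ to $\pm w_i$ and acts trivially on $T^\vee/T$. As $2w_i\notin T$, it fixes $w_i$, and the invariant part of $H^2(S,\mathbb Q)$ has rank at least 4.

On the other hand, a resolution of $Y$ is birational to $X$ and has $h^{2,0}=0$. By the global invariant cycle theorem [De], the invariant part is therefore spanned by restrictions of divisors. After removing the singular fibres and $Z\times\mathbb P^1$ from $Y$, we are left with an open subset of $X$. So these restrictions lie in the span of $H,C_1,C_2,C_3$, which has rank 3. This proves the claim.

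The pencil thus has an isolated intersection with $W_i$ at a smooth point of $\mathcal F_T$, and this persists for nearby pairs. For $i=1,2$ we obtain a covering family whose general image curve $R_i$ satisfies $0<\lambda\cdot R_i\le1$ and $W_i\cdot R_i\ge1$.

These two families of curves coincide. Indeed, let $S$ correspond to a general point of $\mathcal F_T$, and let $X_1,X_2\supset S$ be threefolds from the two families. By (B), both extend over the deformation space of $(S,H)$. By (A), they give isomorphic pairs over the dense set of surfaces of Picard number one. The tangent vector to a pencil depends continuously on the surface and on the base curve in $|H|$. Hence $R_1$ and $R_2$ have the same tangent line at the given general point, so they are leaves of the same foliation. We write $R$ for either of them.

The strict transform of $R$ on a resolution is a free rational curve. Since the singularities are canonical, $K\cdot R\le-2$. Lemma 2.4 now gives
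$$\big(\tfrac12B+D\big)\cdot R\ \ge\ 17\,\lambda\cdot R+2\ \ge\ 19\,\lambda\cdot R.\qquad\Box$$

*Proof of the theorem.* Take $M,h,u,n,y$ from Lemma 2.3, and let $L=h^\perp\subset\Lambda$, so that $T\subset L$. Assume that $\mathcal F_L$ is of general type.

Let $\sum c(\ell)e^{2\pi i\,\ell\cdot z}$ be the Fourier expansion of a modular form at a 0-dimensional cusp. We say that the form *vanishes to order $\mu$ at infinity* if the following holds at every such cusp: $\ell\cdot b\ge\mu$ whenever $c(\ell)\ne0$ and $b\neq0$ is a translation vector of the group lying in the closed positive cone.

**Claim 1:** *There are $\mu>0$ and a non-zero modular form $G$ for $\Gamma_L$ of weight $k<19\mu$ which vanishes to order at least $\mu$ at infinity and along $r^\perp$ for every root $r\in L$.*

Take a smooth projective model which dominates the Baily–Borel compactification. Its canonical class $K'$ is big, so $\mu K'-j\lambda$ has a non-zero section for suitable positive and sufficiently divisible $\mu$ and $j$. Write this section as $G\,(dz)^\mu$. Then $G$ has weight $19\mu-j$.

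The quotient map is ramified along $r^\perp$, so $G$ vanishes there to order at least $\mu$. A primitive translation vector $b$ defines a boundary divisor of a partial toroidal compactification, along which $dz$ has a simple pole. The section is regular along this divisor, and this gives the vanishing at infinity.

**Claim 2:** *There are $\nu_1,\nu_2\ge0$ and an effective $\mathbb Q$-divisor $E$ on $\overline{\mathcal F}_T$ such that*
$$(k+\nu_1+\nu_2)\lambda=\mu\big(\tfrac12B+D\big)+\nu_1W_1+\nu_2W_2+E.\tag{4}$$

Since $\Lambda$ is unimodular, orthogonal projection maps $L$ onto $\mathbb Zu\oplus\mathbb Zy\subset M^\vee$, with kernel $T$. Let $v_2\in L^\vee$ be the coefficient of $y$, and let $L'$ be its kernel. Let $v_1\in L'^\vee$ be the coefficient of $u$. Then
$$\mathcal D_T=v_1^\perp\subset\mathcal D_{L'},\qquad \mathcal D_{L'}=v_2^\perp\subset\mathcal D_L .$$

Put $x_1=2u+w_1\in L'$ and $x_2=n+w_2\in L$. We have $x_i^2=-4$ and $v_ix_i=2$. Hence $v_i'=v_i+x_i$ has the same square and the same discriminant class as $v_i$. Its restriction to $T$ is $w_i$, so it is primitive. By (D), $v_1'$ is $\Gamma_{L'}$-equivalent to $v_1$, and $v_2'$ is $\Gamma_L$-equivalent to $v_2$.

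We regard modular forms as homogeneous functions on the affine cones over the domains. Let $\nu_2$ be the exact order of $G$ along $v_2^\perp$, and set
$$G'=\frac{G}{(v_2\cdot z)^{\nu_2}}\Big|_{\mathcal D_{L'}} .$$
This is a non-zero form of weight $k+\nu_2$ for $\Gamma_{L'}$. It is divisible by $(v_2'\cdot z)^{\nu_2}$, because $G$ is. Let $\nu_1$ be the exact order of $G'$ along $v_1^\perp$, and hence also along $v_1'^\perp$. Set
$$G''=\frac{G'}{(v_1\cdot z)^{\nu_1}}\Big|_{\mathcal D_T}.$$
This is a non-zero form of weight $k+\nu_1+\nu_2$ for $\Gamma_T$.

None of the linear forms $v_1'$, $v_2'$ and $r$, for a root $r\in T$, vanishes identically on $\mathcal D_T$. Therefore $G''$ is divisible by $(w_1\cdot z)^{\nu_1}$, by $(w_2\cdot z)^{\nu_2}$ and by each $(r\cdot z)^\mu$.

In tube coordinates at a cusp of $T$, the function $G''$ is the restriction of a derivative of $G$ with constant coefficients. Its Fourier exponents are thus projections of those of $G$. Since $\Gamma_T\subset\Gamma_L$, it vanishes to order $\mu$ at infinity. Taking the divisor of $G''$ gives (4).

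We now intersect (4) with the curve $R$ of Proposition 2.5. As $R$ is general, $E\cdot R\ge0$. Hence
$$k\,\lambda\cdot R\ \ge\ 19\mu\,\lambda\cdot R+\sum_{i=1}^2\nu_i\,(W_i\cdot R-\lambda\cdot R)\ \ge\ 19\mu\,\lambda\cdot R .$$
This contradicts $k<19\mu$. $\Box$

## 3 Positive Kodaira dimension

Theorem 1.2 follows from Theorem 2.1 and

**Theorem 3.1.** *For $d=48$ and $d=55$ a smooth projective model of $\mathcal F_{2d}$ has geometric genus at least 2.*

We recall the quasi-pullback construction used in [Ko] and [GHS1]. Let $l\in E_8$ be primitive of square $2d$ and orthogonal to exactly 14 roots of $E_8$. Sending a generator $g$ of $\langle-2d\rangle$ to $l$ embeds $L$ in $2U\oplus3E_8(-1)$. The quasi-pullback $F_l$ of Borcherds' form $\Phi_{12}$ [Bo] is then a non-zero cusp form of weight 19 and character $\det$ for $\Gamma_L$. It defines a canonical form on any smooth projective model [GHS1]. Its zero set is the union of the hyperplanes $r^\perp\cap\mathcal D_L$, where $r$ runs through the roots of $2U\oplus3E_8(-1)$ that are not orthogonal to $L$.

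*Proof of the theorem.* Let $\omega_1,\dots,\omega_8$ be the fundamental weights of $E_8$ in Bourbaki's numbering, and let $\theta$ be the highest root. We use the following vectors.

| $d$ | vector | orthogonal root system | product with $\theta$ |
|---|---|---|---|
| 48 | $l=\omega_2+\omega_3+\omega_6$ | $2A_2+A_1$ | 11 |
| 48 | $l'=\omega_1+\omega_5+\omega_7+\omega_8$ | $A_3+A_1$ | 12 |
| 55 | $l=\omega_2+\omega_4+\omega_7$ | $2A_2+A_1$ | 12 |
| 55 | $l'=\omega_3+\omega_5+2\omega_8$ | $2A_2+A_1$ | 13 |

Each has square $2d$ and is orthogonal to 14 roots. It suffices to show that $F_l$ and $F_{l'}$ have different zero sets.

Let $b=l'\cdot\theta$, let $a\in U$ be primitive and isotropic, and put
$$v=a+\frac b{2d}\,g\in L^\vee .$$
This vector is primitive, and $v^2=-b^2/2d\le-3/2$. For the embedding given by $l'$, the root $a+\theta$ projects to $v$. So $F_{l'}$ vanishes on $v^\perp$.

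Suppose that $F_l$ vanishes there too. Then, for the embedding given by $l$, some root projects to a non-zero multiple of $v$. Since $4v^2<-2$, this multiple is $\pm v$. The component of the root in the last copy of $E_8$ is then a root whose product with $l$ is $\pm b$. This is impossible, because $l$ is dominant and $l\cdot\theta<b$. $\Box$

**Remark.** We have not found data as in Lemma 2.3 for $d=53,56,61$, and these cases remain open. The argument also does not determine the exact Kodaira dimension in the ten cases of Theorem 1.1.
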